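\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{natbib}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathcal N}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\diff}{\mathrm d}
\newcommand{\op}{\mathrm{op}}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\tilde}{\widetilde}

\begin{document}

\title{The price of an effective sample:\\ minimax rates for adaptive Monte Carlo in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
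This paper studies how accurately the integrals and the normalizing constant of a density on $\R^d$ can be computed, by any method, from $n$ evaluations of its unnormalized version. The targets are smooth and strongly log-concave, and $n$ ranges from $d^2$ to $e^{cd}$. With $D_n=d/\log^2n$, two minimax rates are obtained, up to powers of $\log d$:
(i) $D_n/n$ for the mean squared error of integral estimates, when the evaluation points do not depend on the integrand;
(ii) $(D_n+D_n^2)/n$ for the squared relative error on the normalizing constant.
For polynomial $n$ no logarithm is lost, so that a relative error $\varepsilon$ on the normalizing constant takes a number of evaluations of exact order $d^2/\varepsilon^2$.
In addition, the ``oracle'' variance of adaptive importance sampling has a threshold at $n=\exp(d^{1/2+o(1)})$. Below it, no method comes within a constant factor of this variance. Above it, a safe importance sampler satisfies the oracle central limit theorem.
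\end{abstract}

\section{Introduction}

A Monte Carlo method sees a density $f=f_U/Z$ on $\R^d$ through evaluations of the unnormalized function $f_U$, and is asked for integrals $\int gf$ and for the constant $Z$. When $f_U$ is expensive, the relevant cost is the number $n$ of evaluations, and $n$ times the mean squared error is the price of one effective sample.

Two theories give different prices. For \textit{Markov chain} methods the price grows with the dimension. Random walk Metropolis pays of order $d$ \citep{rgg,alpw}, and annealing pays of order $d^2$ for the normalizing constant \citep{bcjw}. For \textit{adaptive importance sampling}, \cite{dp} proved that the price tends to one: a kernel estimate of $f$, mixed with a safe density, has the same asymptotic variance as an ``oracle'' that samples from $f$ itself. The dimension is absent from this limit, but it is held fixed while $n\to\infty$. The bandwidth must satisfy $h_n\to0$ and $nh_n^d\to\infty$, so the theorem concerns allocations that are at least exponential in $d$. Neither theory tells how the price passes from $d$ to one, or whether some other method pays less.

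The present work answers both questions for smooth strongly log-concave targets. At every allocation between $d^2$ and $e^{cd}$, and up to powers of $\log d$, the best possible price of an effective sample is
$$D_n=\frac{d}{\log^2n},$$
and the best possible price for the normalizing constant is $D_n+D_n^2$. The lower bounds cover every way of choosing the evaluation points and of processing the values. As in \cite{dp}, the points are chosen for the target and then serve all integrands.

Three consequences follow. At polynomial allocations, the classical prices $d$ and $d^2$ are optimal up to a constant. At $n=\exp(d^\alpha)$ with $0<\alpha\le1/2$, adaptation lowers them to $d^{1-2\alpha}$ and $d^{2-4\alpha}$, and no further. Finally, the oracle variance becomes attainable when $\log n$ passes $d^{1/2+o(1)}$, long before $n$ is exponential in $d$.

The lower bounds come from three tests on a Gaussian random potential. For the upper bounds, a smoothed version of the target is learned first. Its error is polynomially small in $d$, which is far larger than $n^{-1/2}$, and the main difficulty is to remove this bias cheaply. Importance weights do so at the price $D_n+D_n^2$, which is optimal for $Z$. To reach $D_n$ for integrals, we split the correction into a part read from values of the potential and a part read from its derivatives.

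Section \ref{sec:frame} sets the framework and describes the algorithms. The results are in Section \ref{sec:main}, and Section \ref{sec:comments} relates them to earlier work. Sections \ref{sec:lower} to \ref{sec:upper} contain the proofs.

\section{The framework}\label{sec:frame}

\subsection{Background}

Fix $\kappa>1$. Let $\mathcal P_d$ be the set of functions $f_U=e^{-U}$ with $U\in C^2(\R^d)$, $\nabla U(0)=0$ and $I\preceq\nabla^2U\preceq\kappa I$. Write $Z=\int f_U$ and $f=f_U/Z$. An \textit{integrand} is a Borel function $g:\R^d\to[-1,1]$, and its oracle variance is $V(f,g)=\int g^2f-(\int gf)^2$.

\begin{definition}
A scheme with allocation $n$ chooses points $X_1,\ldots,X_n$, where $X_i$ is a measurable function of a random seed and of $f_U(X_1),\ldots,f_U(X_{i-1})$. From the seed and the $n$ values it returns a number $\hat Z>0$ and, for each integrand $g$, a number $\hat I(g)$. The dependence on $g$ is arbitrary, apart from joint measurability along finite-dimensional families of integrands.
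\end{definition}

The two minimax risks are
\begin{align*}
R_n&=\inf_{\text{schemes}}\ \sup_{f_U\in\mathcal P_d}\ \sup_g\ \E\Big(\hat I(g)-\int gf\Big)^2,\\
R_n^Z&=\inf\Big\{\varepsilon^2:\ \text{some scheme has }\sup_{f_U\in\mathcal P_d}\mathbb P\big(|\log(\hat Z/Z)|>\varepsilon\big)\le1/4\Big\}.
\end{align*}
Densities are identified with measures, $\pi(F)$ stands for $\int F\,\diff\pi$, and $\gamma$ is the standard Gaussian density. The norm $\|\cdot\|$ is Euclidean, also for tensors, and $\|\cdot\|_\op$ is the operator norm.

\subsection{The smoothed target and the local problem}

Let $T$ be an integer with $8\kappa\le T\le d$, and set
$$s=\kappa/T\le1/8,\qquad D=s^2d\in[1/d,d].$$
Let $\phi$ be the density of $\N(0,I/T)$. Define the smoothed target $\tilde f=f*\phi$, the conditional density $p_y(x)=f(x)\phi(y-x)/\tilde f(y)$, its mean $m(y)$, and
$$S=\nabla\log\tilde f,\qquad G(y)=p_y(g),\qquad H=(U-U(0))*\phi .$$
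Integration by parts and the Brascamp--Lieb and Cram\'er--Rao inequalities give
\begin{align}\label{eq:score}
S(y)=T(m(y)-y)=-p_y(\nabla U),\qquad (1-s)I\preceq\nabla m=T\Cov(p_y)\preceq\frac T{T+1}I .
\end{align}
In particular $-\nabla^2\log\tilde f\succeq I/2$.

Both algorithms start with a learning stage (Lemma \ref{lem:learn}). It returns a positive density $q$ close to $\tilde f$, and a member of $\mathcal P_d$ whose associated functions $\tilde f^\circ,m^\circ,S^\circ$ stand in for $\tilde f,m,S$. It also returns approximations $G^\circ$ and $H^\circ$ of $G$ and $H$. Given $y$, change variables by $x=m^\circ(y)+z/\sqrt T$ and define $\psi_y$ by
$$e^{\psi_y(z)}=f_U(x)\,\phi(y-x)/\phi(x-m^\circ(y)).$$
In the variable $z$, the law $p_y$ is proportional to $e^{\psi_y}\gamma$, and
\begin{align}\label{eq:psi}
\gamma(e^{\psi_y})=Z\tilde f(y),\qquad \nabla\psi_y(z)=-\frac{\nabla U(x)+S^\circ(y)}{\sqrt T},\qquad\|\nabla^2\psi_y\|_\op\le s.
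\end{align}

A law $\pi\propto e^\psi\gamma$ of this kind is explored as follows. Put $\lambda=1/((1+D)\log^2d)$ and $\gamma^\omega=\N(\sqrt{1-\lambda}\,\omega,\lambda I)$. A \textit{move} from $z$ draws $\omega\sim\gamma^z$ and then, starting at $z$, makes $\lceil C_1\log d\rceil$ independent Metropolis--Hastings steps with proposal $\gamma^\omega$ and target $\pi^\omega\propto e^\psi\gamma^\omega$. The \textit{local kernel} of $\psi$ consists of $\lceil C_1\lambda^{-1}\log d\rceil$ moves. Here $C_1$ is a large absolute constant.

\subsection{Safe annealed importance sampling}

Let $L=\lceil D\rceil$ and let $K_l$ be the local kernel of $(l/L)\psi_y$. A \textit{trajectory} is a vector $(y,z_0,\ldots,z_{L-1})$. Its particle and its weight are
$$x=m^\circ(y)+\frac{z_{L-1}}{\sqrt T},\qquad w=\frac1{q(y)}\exp\Big(\frac1L\sum_{l=0}^{L-1}\psi_y(z_l)\Big).$$
Large weights are truncated, and the mass so removed is restored by a few slow but safe draws.

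\medskip
\noindent\textbf{Safe annealed importance sampling}\\
\textbf{Inputs}: The functions $q$ and $m^\circ$, a pilot estimate $Z_0\in[Z/2,2Z]$, the sizes $N$ and $N'$
\smallskip\hrule
\begin{itemize}
\item generate $N$ forward trajectories, of law $\sQ$: $y\sim q$, $z_0\sim\gamma$, then $z_l\sim K_l(z_{l-1},\cdot)$;
\item generate $N'$ safe trajectories, of law $\sP$: $x\sim f$ by a long Metropolis run, $y\sim\N(x,I/T)$, then $z_{l-1}\sim K_l(z_l,\cdot)$ for $l=L-1,\ldots,1$;
\item with $\bar w=\min(w,d^6Z_0)$, $\varrho=1-\bar w/w$ and the empirical laws $\sQ_N,\sP_{N'}$, return
$$\hat Z=\frac{\sQ_N(\bar w)}{1-\sP_{N'}(\varrho)},\qquad\hat I(g)=\frac{\sQ_N(\bar w\,g(x))}{\hat Z}+\sP_{N'}(\varrho\,g(x)).$$
\end{itemize}
\hrule\medskip

The estimate $\hat I(g)$ is an average of $g$ over the particles, with nonnegative weights that sum to one. When $D\le1$ no kernel is used, and the forward particles come from a mixture of Gaussian kernels of bandwidth $T^{-1/2}$.

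\subsection{Correction without weights}

The second algorithm rests on an exact expression for the error of the learned approximation.

\begin{lemma}[correction formula]\label{lem:identity}
Let $\bar G=G^\circ-\tilde f^\circ(G^\circ)$ and $B=(H^\circ-H)\circ m^\circ$. There is a vector field $u$ with $\|u\|\le3$, depending only on $\tilde f^\circ$ and $G^\circ$, such that
\begin{align}\label{eq:identity}
\int gf=\tilde f^\circ(G^\circ)+\tilde f\Big(G-G^\circ+B\bar G+u\cdot(S-S^\circ-\nabla B)-B\,u\cdot(S-S^\circ)\Big).
\end{align}
\end{lemma}

The algorithm draws points $y\sim\tilde f$ and estimates the expression in the large parentheses at each of them, with $O(d^4)$ evaluations. The formula would also hold with $B=0$. The role of $B$ is that $\nabla B$ cancels the part of $S$ that is linear in $U$, and what remains of $S$ can be estimated with a variance smaller by a factor of order $T$. The local estimates are given in Section \ref{sec:stein}.

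\section{Minimax rates}\label{sec:main}

\subsection{Assumptions}

\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} The target belongs to $\mathcal P_d$, and $d$ exceeds a constant depending on $\kappa$.
\item\label{H2} The allocation satisfies $d^2\le n\le\exp(c_0d)$, where $c_0=e^{-28}$.
\end{enumerate}
Both assumptions are in force throughout. The letters $c$ and $C$ denote positive constants that depend only on $\kappa$, and $a\ll b$ means $a/b\to0$ as $d\to\infty$. We use
$$D_n=\frac d{\log^2n},\qquad k_n=\frac{\log n}{\log(d/\log n)},\qquad\underline D_n=\frac d{k_n^2\log k_n},\qquad\delta=d^{-20}.$$
Since $2\le k_n\le\log n\le d$, we have $\underline D_n\ge D_n/\log d$.

\subsection{Preliminary results}

The next three lemmas are proved in Section \ref{sec:prelim}. The first two show that the local problem behaves as if its dimension were $D$.

\begin{lemma}[local variance]\label{lem:var}
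Let $s>0$, let $\psi\in C^2(\R^d)$ satisfy $\|\nabla^2\psi\|_\op\le s$, and put $\pi_\beta\propto e^{\beta\psi}\gamma$ and $\Lambda(\beta)=\log\gamma(e^{\beta\psi})$. For $|\beta|\le1/(4s)$,
$$\Lambda''(\beta)=\Var_{\pi_\beta}(\psi)\le\tfrac43\pi_\beta(\|\nabla\psi\|^2)\le5\big(\|\nabla\psi(0)\|^2+s^2d\big).$$
\end{lemma}

\begin{lemma}[local mixing]\label{lem:mix}
Let $\|\nabla^2\psi\|_\op\le s=\kappa/T$ and $\pi\propto e^\psi\gamma$. The local kernel $K$ is reversible for $\pi$ and uses $\Gamma\le C(1+D)\log^4d$ evaluations. If $\|\nabla\psi(0)\|\le2\sqrt D$, then $\int\pi(\diff z)\|K(z,\cdot)-\pi\|_\TV\le\delta$.
\end{lemma}

\begin{lemma}[learning stage]\label{lem:learn}
There is $c_1\in(0,1)$, depending on $\kappa$, with the following property. Suppose that $T=\lfloor c_1\log n/\log^3d\rfloor\ge8\kappa$. From at most $\sqrt n$ evaluations, chosen without knowledge of $g$, one can compute a positive density $q$ and functions $m^\circ,H^\circ,G^\circ$, each associated with some member of $\mathcal P_d$, of which only $G^\circ$ depends on $g$. For each $g$, with probability at least $1-2n^{-2}$, one has $\|q-\tilde f\|_\TV\le\delta$ and $\tilde f(\Omega)\ge1-\delta$, where
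$$\Omega=\big\{\|m^\circ-m\|+|G^\circ-G|+|H^\circ-H|\circ m^\circ+\|\nabla H^\circ-\nabla H\|\circ m^\circ\le\delta\big\}.$$
\end{lemma}

\subsection{Main results}

The first theorem is proved in Section \ref{sec:lower}. It supplies all the lower bounds of the following ones, whose upper bounds are proved in Section \ref{sec:upper}.

\begin{theorem}[lower bounds]\label{th:lower}
Under \ref{H1} and \ref{H2}, $nR_n\ge c\underline D_n$ and $nR_n^Z\ge c(\underline D_n+\underline D_n^2)$.
\end{theorem}

\begin{theorem}[minimax rates]\label{th:main}
Under \ref{H1} and \ref{H2},
\begin{align*}
\frac c{\log d}\,D_n&\le nR_n\le C\log^{10}(d)\,D_n,\\
\frac c{\log^2d}\,(D_n+D_n^2)&\le nR_n^Z\le C\log^{16}(d)\,(D_n+D_n^2).
\end{align*}
\end{theorem}

When $n\le d^a$ the number $k_n$ is bounded in terms of $a$, and the logarithms disappear.

\begin{theorem}[polynomial allocations]\label{th:poly}
Under \ref{H1} and \ref{H2}, $nR_n\le Cd$ and $nR_n^Z\le Cd^2$. If moreover $n\le d^a$, then $nR_n\ge c_ad$ and $nR_n^Z\ge c_ad^2$, where $c_a>0$ depends only on $a$ and $\kappa$.
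\end{theorem}

Thus, for small $\varepsilon$ with $1/\varepsilon$ at most polynomial in $d$, the number of evaluations needed to compute $Z$ with relative error $\varepsilon$ has exact order $d^2/\varepsilon^2$. The last theorem locates the onset of the oracle variance.

\begin{theorem}[threshold for the oracle variance]\label{th:oracle}
Let $d\to\infty$ under \ref{H1} and \ref{H2}.
\begin{enumerate}[label=(\roman*)]
\item If $\log n\ll\sqrt{d\log d}$, then $nR_n\to\infty$.
\item If $\sqrt d\log^3d\ll\log n$, then safe annealed importance sampling, with $n$ evaluations in all, satisfies
$$\sup_{f_U\in\mathcal P_d}\ \sup_g\ \Big|n\,\E\Big(\hat I(g)-\int gf\Big)^2-V(f,g)\Big|\to0 .$$
Along any sequence of targets and integrands with $V(f,g)\to v^*$, the variable $\sqrt n\big(\hat I(g)-\int gf\big)$ converges in law to $\N(0,v^*)$.
\end{enumerate}
\end{theorem}

Part (i) follows from Theorem \ref{th:lower}, because in that range $k_n\le3\log n/\log d$ and hence $\underline D_n\to\infty$.

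\section{General comments on the main results}\label{sec:comments}

\paragraph{Related literature on complexity}
The worst-case error of integration against an unnormalized density was studied by \cite{mn}, and \cite{hb} give rates for the normalizing constant in fixed dimension. On the present class, the best lower bound we know for $Z$ is that of \cite{gll}: $d^{1-o(1)}/\varepsilon^{2-o(1)}$ calls returning the value and the gradient. Theorem \ref{th:poly} gives the exact order when only values are returned. Test (b) of Section \ref{sec:lower} uses only that each observation is a linear functional of the potential. Counting a gradient as $d$ such functionals, it also gives the lower bound $c_ad/\varepsilon^2$ for gradient calls, for small $\varepsilon\ge d^{-a}$. Drawing a single approximate sample is a different task, for which $d^{o(1)}$ gradient calls suffice \citep{openai}.

\paragraph{Related literature on learning}
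\cite{baliga} studies the estimation of densities of this class from independent samples. That work finds a Kullback--Leibler error $d/k^2$ at polynomial degree $k$ and a sample size $d^{\Theta(\sqrt d)}$ in total variation, and shows that noisy scores are much cheaper to learn. Its lower bounds use the same spherical Gaussian field as ours. We therefore claim no novelty for the scale $d/k^2$, and Lemma \ref{lem:learn} is a form of the same phenomenon; see also the entropy estimates of \cite{bk}. What is new here is that this scale is the price of an effective sample. This does not follow from learning bounds. Plain importance sampling from a density at divergence $D$ typically costs $e^D$ \citep{cd}, and lower bounds for independent samples do not apply to exact, adaptively chosen evaluations.

\paragraph{Origin of the tools}
The random field is the spherical spin glass of \cite{cs}, and test (c) uses the variant of Schur's product theorem due to \cite{vyb}. The learning stage follows the stochastic localization of \cite{eldan}, each step being trained under the law produced by the previous ones, as in \cite{rb}. The annealed weights are those of \cite{neal}, and their safe correction is related to defensive mixtures \citep{hes,dp} and bridge sampling \citep{mw}. The local kernel is an auxiliary, or proximal, sampler \citep{tp,lst}. With $B=0$, formula \eqref{eq:identity} is a Stein control variate \citep{ac,ogc}. The separate treatment of a few noisy directions recalls \cite{hutch}.

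\paragraph{Limitations}
Only evaluations of $f_U$ are counted. The learning stage searches very large finite sets, and the second algorithm uses exact integrals of known functions and finite differences with very small steps. The upper bounds of Theorems \ref{th:main} and \ref{th:oracle} thus describe what the evaluations make possible, and are not claims about running time. We have not determined the exact powers of $\log d$, the dependence on $\kappa$, or the rate when the points may be tailored to a single integrand.

\section{Proof of the lower bounds}\label{sec:lower}

After a dilation of $\R^d$, it is enough to use potentials with $\nabla U(0)=0$ and $\|\nabla^2U-I\|_\op\le(\kappa-1)/(\kappa+1)$. Call such targets \textit{admissible}.

\subsection{The random target}

Let $k$ be an even integer in $[12k_n,14k_n]$. With $t=d/\log n\ge e^{28}$ we have $d/(2k)\ge t\log(t)/28\ge t$, so that
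\begin{align}\label{eq:k}
(2k/d)^{k/2}\le t^{-6k_n}=n^{-6}.
\end{align}
Fix a smooth function $\chi_0:\R\to[0,1]$, equal to $1$ on $[1/2,2]$ and to $0$ outside $[1/4,3]$. For a tensor $J\in(\R^d)^{\otimes k}$ define
$$\chi(x)=\chi_0\Big(\frac{\|x\|}{\sqrt d}\Big),\qquad\Phi(x)=\chi(x)\Big(\frac x{\|x\|}\Big)^{\otimes k},\qquad f_U=\gamma\,e^{\sigma\langle J,\Phi\rangle},\qquad\sigma^2=\frac{c_2\,d}{k^2\log k},$$
where $c_2\in(0,1)$ is fixed below. Then $\sigma^2\ge c\underline D_n$ and $1/n\le\sigma^2\le d/4-1$.

\begin{lemma}\label{lem:hess}
If $J$ is standard Gaussian, then $\E\sup_x\|\nabla^2\langle J,\Phi(x)\rangle\|_\op\le Ck\sqrt{\log(k)/d}$.
\end{lemma}

\begin{proof}
Put $\Phi_1(z)=\Phi(\sqrt d\,z)$. For $j\le3$ and unit vectors $v_1,\ldots,v_j$, we claim that $\|\partial_{v_1}\cdots\partial_{v_j}\Phi_1\|\le Ck^{j/2}$. By the Leibniz rule it suffices to treat $(z/\|z\|)^{\otimes k}$ on $\|z\|\ge1/4$. The squared norm is then a derivative of order $2j$ of $R(z,z')^k$ at $z=z'$, where $R=z\cdot z'/(\|z\|\|z'\|)$. The directional derivatives of $R$ are bounded independently of $d$, and on the diagonal $R=1$ and $\nabla R=0$. In Fa\`a di Bruno's formula only partitions without singletons contribute. They have at most $j$ blocks, so each contributes at most $Ck^j$. This proves the claim.

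The Gaussian process $\langle J,\partial_v^2\Phi_1(z)\rangle$, indexed by $\|z\|\le3$ and $\|v\|=1$, therefore has standard deviation at most $Ck$, and its canonical metric is at most $Ck^{3/2}$ times the Euclidean one. Dudley's inequality bounds the expected supremum of its absolute value by
$$Ck+C\int_0^{Ck}\sqrt{d\log(Ck^{3/2}/t)}\,\diff t\le Ck\sqrt{d\log k}.$$
Returning to the variable $x$ divides the Hessian by $d$.
\end{proof}

For $0\le\varsigma\le\sigma$ let $\bar Z_\varsigma=\gamma(e^{\varsigma^2\chi^2/2})$ and $\nu_\varsigma=e^{\varsigma^2\chi^2/2}\gamma/\bar Z_\varsigma$. This law is rotation invariant. The weight is largest where $\chi=1$, so $\nu_\varsigma(\chi=1)\ge\gamma(\chi=1)\ge1/2$.

\begin{lemma}\label{lem:second}
Let $J,J'$ be jointly Gaussian and standard, with cross-covariance a multiple of the identity. Let $b\in\{0,1\}$ and let $\varphi$ be a deterministic function with $|\varphi|\le2$. Then $\mathcal I=\gamma\big(\varphi\,e^{\langle\varsigma J+\mathrm ibJ',\Phi\rangle}\big)/\bar Z_\varsigma$ satisfies $\mathbb P(|\mathcal I-\E\mathcal I|>n^{-2})\le2d/n^2$.
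\end{lemma}

\begin{proof}
Let $W(x)$ be the exponential. Then $|\E W(x)|\le e^{\varsigma^2\chi(x)^2/2}$, and the covariance of $W(x)$ and $W(x')$ is $\E W(x)\,\overline{\E W(x')}\,(e^{(\varsigma^2+b^2)\langle\Phi(x),\Phi(x')\rangle}-1)$. Moreover $0\le\langle\Phi(x),\Phi(x')\rangle\le R^k\le R^2$ and $\varsigma^2+b^2\le d/4$. Under $\nu_\varsigma\otimes\nu_\varsigma$ the cosine $R$ is a coordinate of a uniform point of the sphere, and its even moments are at most those of $\N(0,1/d)$. Hence
$$\E|\mathcal I-\E\mathcal I|^2\le d\,\E\big[R^ke^{dR^2/4}\big]\le d\,(k/d)^{k/2}2^{(k+1)/2}\le2dn^{-6}$$
by \eqref{eq:k}. Apply Chebyshev's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{th:lower}}

Take the integrand $g=\sin\langle J',\Phi\rangle$. Under the null prior, $J$ and $J'$ are independent standard Gaussian tensors. With $\rho=1/(10\sqrt n)$, consider three alternatives:
\begin{enumerate}[label=(\alph*)]
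\item $J$ and $J'$ are standard, with cross-covariance $\rho I$;
\item $J\sim\N(0,(1-\rho)I)$, independent of $J'$;
\item $J\sim\N(\rho\,\mathbb I,I)$, independent of $J'$.
\end{enumerate}
In (c), tensors of order $k$ are viewed as matrices acting on $(\R^d)^{\otimes k/2}$, and $\mathbb I$ is the identity matrix, so that $\langle\mathbb I,\Phi\rangle=\chi$. We have $\|\nabla^2\chi\|_\op\le C/d$. By Lemma \ref{lem:hess} and Markov's inequality, we can fix $c_2$ so that the target is admissible with probability at least $0.98$ under each of the four priors.

\paragraph{The answers are separated}
By Lemma \ref{lem:second}, each statement in this paragraph holds with probability at least $0.99$, up to an error $O(n^{-2})$. Under the null, $\int gf=0$ and $\log Z=\log\bar Z_\sigma$. Under (a), $Z\int gf$ is the imaginary part of $\gamma(e^{\langle\sigma J+\mathrm iJ',\Phi\rangle})$, so
$$\int gf=\nu_\sigma\big(e^{-\chi^2/2}\sin(\rho\sigma\chi^2)\big)\ge\rho\sigma/4 .$$
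Under (b), $\log Z=\log\bar Z_\varsigma$ with $\varsigma^2=(1-\rho)\sigma^2$, and Jensen's inequality gives
$$\log\bar Z_\sigma-\log\bar Z_\varsigma=\log\nu_\varsigma\big(e^{\rho\sigma^2\chi^2/2}\big)\ge\rho\sigma^2/4 .$$
Under (c), $\log Z-\log\bar Z_\sigma=\log\nu_\sigma(e^{\rho\sigma\chi})\ge\rho\sigma/2$. All three gaps are at least $cn^{-3/2}$, so the errors are negligible.

\paragraph{The observations are not separated}
Fix a scheme and its seed. Let $e_1,\ldots,e_n$ be obtained from $\Phi(X_1),\ldots,\Phi(X_n)$ by the Gram--Schmidt process, with $e_i=0$ when $\Phi(X_i)$ lies in the span of its predecessors. Put $\zeta_i=\langle J,e_i\rangle$. The first $i$ observed values, and hence $e_{i+1}$, are functions of $\zeta_1,\ldots,\zeta_i$ that do not depend on the prior. If $J\sim\N(J_0,vI)$, then $\zeta_i$ has law $\N(\langle J_0,e_i\rangle,v\|e_i\|^2)$ given the past. We use the chain rule to bound the Kullback--Leibler divergence of the law of $(J',\zeta_1,\ldots,\zeta_n)$ under each alternative from its law under the null.

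In case (a), $J\sim\N(\rho J',(1-\rho^2)I)$ given $J'$. A step with $e_i\ne0$ contributes
$$\tfrac12\big(\rho^2\langle J',e_i\rangle^2-\rho^2-\log(1-\rho^2)\big).$$
Writing $J'=\rho J+\sqrt{1-\rho^2}J''$ with $J''$ independent of $J$ shows that $\langle J',e_i\rangle$ is standard Gaussian given $\zeta_1,\ldots,\zeta_{i-1}$. So the divergence is at most $-\frac n2\log(1-\rho^2)\le n\rho^2$.

In case (b) it is at most $\frac n2(-\rho-\log(1-\rho))\le n\rho^2$.

In case (c) it equals $\frac12\rho^2\,\E\sum_i\langle\mathbb I,e_i\rangle^2$. Let $F$ be the span of the $n$ tensors $X_i^{\otimes k/2}$. Every $e_i$ lies in $F\otimes F$, and the projection of $\mathbb I$ on $F\otimes F$ has squared norm $\dim F\le n$. So the divergence is again at most $n\rho^2$.

\paragraph{Conclusion}
Since $n\rho^2=1/100$, Pinsker's inequality bounds each total variation distance by $0.08$. Compare the estimate with the midpoint of the corresponding gap. Under one of the two priors it falls on the wrong side with probability at least $0.46$. With probability at least $0.43$, the target is then admissible and the error exceeds a quarter of the gap. By Fubini's theorem, the error is that large with probability at least $0.43$ for some fixed admissible target and some fixed integrand. Case (a) gives $R_n\ge c\sigma^2/n$, and cases (b) and (c) give $R_n^Z\ge c\max(\sigma^4,\sigma^2)/n$. \qed

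\section{Proof of the preliminary results}\label{sec:prelim}

\subsection{Standard facts}\label{sec:facts}

Let $\pi\propto e^{-W}$ with $\nabla^2W\succeq\tau I$ and mode $x^*$. We use the following properties \citep{bgl}. The Poincar\'e inequality holds with constant $1/\tau$. A $1$-Lipschitz function is sub-Gaussian with variance proxy $1/\tau$. One has $\pi(\|x-x^*\|^2)\le d/\tau$. Tilting by $e^{v\cdot x}$ moves $\pi$ by at most $\|v\|/\tau$ in the Wasserstein distance $W_2$.

Suppose also that $\nabla^2W\preceq\kappa\tau I$, and consider random walk Metropolis with increments $\N(0,I/(\kappa\tau d))$. By \citet[Theorem 1 and the mixing bound stated after it]{alpw}, its $L^2$ spectral gap is at least $c/d$, and from $\N(x^*,I/(\kappa\tau))$ it reaches $\chi^2$-divergence $\varepsilon$ within $Cd\log(d/\varepsilon)$ steps. In particular, a stationary average of $F$ over $N$ steps has variance at most $Cd\Var_\pi(F)/N$.

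\paragraph{Exact draws}
Let $p_{t,\theta}(x)\propto f(x)\exp(\theta\cdot x-t\|x\|^2/2)$, with $0\le t\le d$ and $\|\theta\|\le e^d$. Here $\tau=1+t$. Gradient descent with finite differences locates the mode within $1/d$ in $Cd$ steps. The Gaussian law centered at that point with covariance $I/(\kappa\tau)$ has $\chi^2$-divergence at most $e^{Cd}$ from $p_{t,\theta}$. So $Cd^2$ evaluations in all give a draw within $e^{-d}$ of $p_{t,\theta}$ in total variation. We treat such draws as exact. There are at most $n$ of them, and the values of $\theta$ that occur have second moments polynomial in $d$. By \ref{H2}, this convention changes probabilities by at most $n^{-2}$.

\subsection{Proof of Lemma \ref{lem:var}}

The potential of $\pi_\beta$ has Hessian at least $\frac34I$, which gives the first inequality. Put $a=\|\nabla\psi(0)\|$ and $M^2=\pi_\beta(\|z\|^2)$. Integration by parts gives
$$d=\pi_\beta\big(z\cdot(z-\beta\nabla\psi)\big)\ge\tfrac34M^2-|\beta|aM,\qquad\text{so}\qquad M\le\tfrac43|\beta|a+\sqrt{4d/3}.$$
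Hence $\pi_\beta(\|\nabla\psi\|^2)^{1/2}\le a+sM\le\frac43a+s\sqrt{4d/3}$, and the second inequality follows. \qed

\subsection{Proof of Lemma \ref{lem:mix}}

If $z\sim\pi$ and $\omega\sim\gamma^z$, the law of $z$ given $\omega$ is $\pi^\omega$. A move is therefore reversible for $\pi$, and so is $K$. The bound on the cost is immediate.

Let $K_0$ be the ideal move, which draws exactly from $\pi^\omega$. The potential of $\pi^\omega$ has Hessian at least $(1/\lambda-s)I$, and $\omega$ enters through a linear tilt. Hence $K_0$ contracts $W_2$ by the factor $(1-\lambda)/(1-s\lambda)\le1-\lambda/2$. Also $\|K_0(z,\cdot)-K_0(z',\cdot)\|_\TV\le\|z-z'\|/\sqrt\lambda$. Therefore
$$\int\pi(\diff z)\|K_0^{j+1}(z,\cdot)-\pi\|_\TV\le C\sqrt{d/\lambda}\;e^{-j\lambda/2},$$
which is below $\delta/2$ for the prescribed number of moves. This number is at most $d^2$. By stationarity and telescoping, it remains to show that one move differs from $K_0$ by at most $d^{-23}$ in total variation, on average over $z\sim\pi$.

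By the bound on $M$ above and concentration, $\|\omega\|\le C\sqrt d$ outside an event of probability $e^{-d}$. Fix such an $\omega$. The function $z'\mapsto\psi(\sqrt{1-\lambda}\,\omega+\sqrt\lambda z')$ has Hessian bounded by $\lambda s$ and gradient at the origin bounded by $C\sqrt{\lambda D}$. By Lemma \ref{lem:var}, its function $\Lambda$ satisfies $\Lambda''\le C/\log^2d$ on $[0,\log^2d]$. With $\varpi=\pi^\omega/\gamma^\omega$ and $r=\lceil25\log_2d\rceil$, we get
$$\pi^\omega(\varpi>2)\le2^{-r}\gamma^\omega(\varpi^{r+1})=2^{-r}e^{\Lambda(r+1)-(r+1)\Lambda(1)}\le Cd^{-25}.$$
From any point of $\{\varpi\le2\}$, the Metropolis--Hastings kernel dominates one half of the restriction of $\pi^\omega$ to this set. Two chains started independently from $\pi^\omega$ can thus be coupled so that they fail to meet in $j$ steps with probability at most $(3/4)^j+Cjd^{-25}$. For $j=\lceil C_1\log d\rceil$ this is at most $d^{-24}$. It bounds the average distance to $\pi^\omega$ after $j$ steps, as required. \qed

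\subsection{Proof of Lemma \ref{lem:learn}}

The proof uses two lemmas. The first is the usual iteration of the Poincar\'e inequality on Appell polynomials.

\begin{lemma}\label{lem:analytic}
Let $\pi_\theta\propto e^{\theta\cdot x-W(x)}$ with $\nabla^2W\succeq\tau I$, and let $\varphi$ have polynomial growth. For $r\ge1$,
$$\|\nabla_\theta^r\,\pi_\theta(\varphi)\|\le r!\,\tau^{-r/2}\Var_{\pi_\theta}(\varphi)^{1/2}.$$
\end{lemma}

\begin{proof}
Let $e_v(x)=e^{v\cdot x}/\pi_\theta(e^{v\cdot x})$. For a symmetric tensor $E$ of order $r$ and norm one, let $P(x)=\langle\nabla_v^re_v(x),E\rangle|_{v=0}$. This is a polynomial of degree $r$, and $\langle\nabla_\theta^r\pi_\theta(\varphi),E\rangle=\pi_\theta(\varphi P)$. Since $\pi_\theta(\nabla_x^je_v)=v^{\otimes j}$, we have $\pi_\theta(\nabla^jP)=0$ for $0\le j<r$, and $\nabla^rP=r!E$. Applying the Poincar\'e inequality $r$ times gives $\pi_\theta(P^2)\le(r!)^2\tau^{-r}$. Conclude by the Cauchy--Schwarz inequality.
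\end{proof}

\begin{lemma}\label{lem:net}
Put $\eta=d^{-70}$. Let $\mu$ be the image of a standard Gaussian vector of dimension $p\le d^{46}$ under a known $\ell$-Lipschitz map $\mathcal T$ into $\R^d$. Let $\mathcal C$ be a known class of smooth maps on $\R^d$, with at most $d+1$ components, such that
$$\|\nabla^rF\|_{L^2(\mu)}\le\eta^{-1}r!\,(2\sqrt T/\ell)^r\qquad\text{for all }F\in\mathcal C,\ r\ge0 .$$
Suppose that some $F\in\mathcal C$ is observed, with errors at most $\eta$, at $\exp(CT\log^3d)$ independent points of law $\mu$. Then one can select $F^\circ$, in a finite subset of $\mathcal C$ determined by $\mathcal T$, such that $\mu(\|F^\circ-F\|>3\eta)\le\eta$ with probability at least $1-e^{-d}$.
\end{lemma}

\begin{proof}
Let $r=\lceil4\log(1/\eta)\rceil$ and $k=30Tr^2$. Let $\Pi F$ be the projection of $F\circ\mathcal T$ on the polynomials of degree less than $k$. The Hermite expansion gives $\|F\|^2\le\|\Pi F\|^2+(\ell^2/k)\|\nabla F\|^2$, all norms being in $L^2$. Iterating,
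\begin{align}\label{eq:iter}
\|F\|^2\le\sum_{j<r}(\ell^2/k)^j\|\Pi\nabla^jF\|^2+(\ell^2/k)^r\|\nabla^rF\|^2 .
\end{align}
For $F\in\mathcal C$ and $j\le r$, the hypothesis gives $(\ell^2/k)^{j/2}\|\nabla^jF\|\le e^{-j}/\eta$. So the vector $\big((\ell^2/k)^{j/2}\Pi\nabla^jF\big)_{j<r}$ lies in a ball of radius $2/\eta$, in dimension at most $(d+1)rd^r(p+1)^k\le\exp(CT\log^3d)$. Cover this ball by sets of diameter $\eta^2/2$ and apply \eqref{eq:iter} to differences. This gives an $\eta^2$-net of $\mathcal C$ in $L^2(\mu)$, contained in $\mathcal C$, whose cardinality has logarithm at most $\exp(CT\log^3d)$.

Select the element $F'$ of the net with the smallest proportion of points at which it differs from the observation by more than $2\eta$. This proportion lies between the empirical frequencies of $\{\|F'-F\|>3\eta\}$ and $\{\|F'-F\|>\eta\}$. By Hoeffding's inequality and a union bound, all these frequencies are within $\eta/3$ of their means with probability at least $1-e^{-d}$. Some element of the net has $\mu(\|F'-F\|>\eta)\le\eta^2$, and the conclusion follows.
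\end{proof}

\paragraph{End of the proof of Lemma \ref{lem:learn}}
Put $h=d^{-44}$, $M=T/h$ and $\tau_j=1+jh$. Let $m_j(\theta)$ be the mean of $p_{jh,\theta}$. This map is $\tau_j^{-1}$-Lipschitz and $\|m_j(0)\|\le\sqrt d$. With $X\sim f$ and independent standard Gaussian vectors $\xi_j$, define
$$\Theta_0=0,\qquad\Theta_{j+1}=\Theta_j+hX+\sqrt h\,\xi_{j+1}.$$
Then $\Theta_M/T\sim\tilde f$, and the law of $X$ given $\Theta_1,\ldots,\Theta_j$ is $p_{jh,\Theta_j}$.

We first compare $\Theta$ with the Euler chain, whose transition from $\theta$ is $\N(\theta+hm_j(\theta),hI)$. Let $\bar X,\bar X'$ be independent draws from $p_{jh,\theta}$, minus their mean. The $\chi^2$-divergence of the true transition from the Euler one satisfies
$$1+\chi^2=\E e^{h\bar X\cdot\bar X'}\le\E e^{h^2\|\bar X\|^2/2}=\E e^{h\bar X\cdot\xi_1}\le\E e^{h^2\|\xi_1\|^2/2}\le e^{dh^2},$$
where sub-Gaussianity was used twice. So the Kullback--Leibler divergence between the two path laws is at most $Mdh^2\le d^{-42}$, and their total variation distance is at most $d^{-21}$.

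Now define the learned chain by $\theta_0=0$ and
$$\theta_{j+1}=\theta_j+hm_j^\circ(\theta_j)+\sqrt h\,\xi_{j+1}.$$
Here $m_j^\circ$ is selected by Lemma \ref{lem:net} among the maps $m_j$ of all members of $\mathcal P_d$, with $\mu$ the law of $\theta_j$. This law is known once $m_0^\circ,\ldots,m_{j-1}^\circ$ have been selected. We check the hypotheses. The Lipschitz constant $\ell_j$ of $\theta_j$, as a function of $(\xi_1,\ldots,\xi_M)\in\R^{Md}$, satisfies $\ell_{j+1}^2\le(\tau_{j+1}/\tau_j)^2\ell_j^2+h$. Hence $\ell_j^2/\tau_j^2\le\sum_{i\ge1}h/\tau_i^2\le1$, and we may take $\ell=\tau_j$. Lemma \ref{lem:analytic} gives
$$\|\nabla^rm_j\|\le\sqrt d\,r!\,\tau_j^{-r/2}\le\sqrt d\,r!\,(2\sqrt T/\ell)^r,\qquad r\ge1.$$
For $r=0$, use $\|\theta_j\|/\tau_j\le T\sqrt d+\|(\xi_1,\ldots,\xi_M)\|$, whose $L^2$ norm is at most $d^{24}$.

If all selections succeed, a step by step coupling shows that the learned chain is within $4M\eta\le d^{-21}$ of the Euler chain in total variation. Let $q$ be the density of $\theta_M/T$ and let $m^\circ(y)=m_M^\circ(Ty)$. Then $\|q-\tilde f\|_\TV\le2d^{-21}$.

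Apply Lemma \ref{lem:net} twice more with $\ell=2$: to $G$ under $q$, and to $(H,\nabla H)$ under the image of $q$ by $m^\circ$. The classes are again obtained by letting the target range over $\mathcal P_d$. The derivative bounds come from Lemma \ref{lem:analytic} with $\theta=Ty$. For $H$ and $\nabla H$ it is applied to $W=T\|x\|^2/2$, and the required moments follow from $\|\nabla U(x)\|\le\kappa\|x\|$. We obtain $q(\Omega)\ge1-3\eta$, and hence $\tilde f(\Omega)\ge1-\delta$.

It remains to produce the observations. Each of $m_j(\theta)$, $G(y)$, $H(x)$ and $\nabla H(x)$ is the mean of a variable of total variance at most $Cd$ that can be simulated with $Cd^2$ evaluations. For the first two, use an exact draw. For $H(x)$, use the average of $U-U(0)$ at the two points $x\pm\xi/\sqrt T$, with $\xi\sim\gamma$. The gradient of this average in $\xi$ has norm at most $s\|\xi\|$, so its variance is at most $D$. For $\nabla H(x)$, use finite differences at $x+\xi/\sqrt T$. Coordinatewise medians of averages then give accuracy $\eta$, with failure probability $e^{-d}$, at a cost polynomial in $d$. None of these evaluations depends on $g$. Their total number is $\exp(CT\log^3d)$, which is at most $\sqrt n$ if $c_1$ is small. A union bound completes the proof. \qed

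\section{Proof of the upper bounds}\label{sec:upper}

\subsection{Proof of Theorem \ref{th:poly}}

Run random walk Metropolis from $\N(0,I/\kappa)$ with $n$ evaluations, and average $g$ over the second half of the run. This half is within $1/n$ of stationarity in total variation, so $R_n\le Cd/n$ by Section \ref{sec:facts}.

For $Z$, let $\psi=\log(f_U/\gamma)$ and $\Lambda(\beta)=\log\gamma(e^{\beta\psi})$. For $\beta\in[0,1]$ the function $e^{\beta\psi}\gamma$ belongs to $\mathcal P_d$. Under the corresponding law, $\psi$ has mean $\Lambda'(\beta)$ and variance $\Lambda''(\beta)\le\kappa^2d$. Moreover $\log Z=\int_0^1\Lambda'$. Split $[0,1]$ into $M=\lceil n^{1/3}\rceil$ equal intervals, and draw $\beta_j$ uniformly in the $j$th one, independently. The average of the $\Lambda'(\beta_j)$ has mean $\log Z$ and variance at most $Cd^2/M^3\le Cd^2/n$.

Estimate each $\Lambda'(\beta_j)$ from the second half of an independent run with $\lfloor n/M\rfloor$ evaluations. Since $d\log n\ll n/M$, each such half is within $1/n$ of stationarity. For stationary runs, the added variance is at most $M^{-1}\cdot Cd^2M/n$. Chebyshev's inequality gives $R_n^Z\le Cd^2/n$. \qed

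\medskip
Let $T$ now be as in Lemma \ref{lem:learn}. If $T<8\kappa$, then $d\le CD_n\log^6d$ and Theorem \ref{th:main} follows from Theorem \ref{th:poly}. We therefore assume $T\ge8\kappa$. Then $n$ exceeds every fixed power of $d$ for large $d$, and $D\le CD_n\log^6d$. It suffices to prove
\begin{align}\label{eq:goal}
nR_n^Z\le C(D+D^2\log^4d),\qquad nR_n\le CD\log^4d .
\end{align}
All our estimates of integrals lie in $[-1,1]$, so events of probability $O(n^{-2})$ can be ignored. We condition on a successful learning stage. By \eqref{eq:score} and \eqref{eq:psi}, for $y\in\Omega$,
\begin{align}\label{eq:good}
\|\nabla\psi_y(0)\|\le T^{-1/2}\big(\kappa\sqrt{d/T}+(\kappa+T)\delta\big)\le2\sqrt D .
\end{align}
So Lemma \ref{lem:mix} applies to $\beta\psi_y$ for $\beta\in[0,1]$, and Lemma \ref{lem:var} gives $\Lambda''\le25D$ on $[0,2]$ for $\psi_y$.

\subsection{The normalizing constant, and Theorem \ref{th:oracle}}

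The pilot $Z_0$ is the median of $Cd$ estimates from Theorem \ref{th:poly}. It costs $Cd^3$ evaluations and fails with probability at most $e^{-d}$, and we condition on its success. A forward trajectory costs one evaluation if $D\le1$, and at most $CD^2\log^4d$ otherwise. A safe trajectory costs at most $d^3$. Take $N'=\lfloor n/d^4\rfloor$, and spend the remaining $(1-o(1))n$ evaluations on forward trajectories.

Given $y$, let $\pi^l\propto e^{(l/L)\psi_y}\gamma$. By \eqref{eq:psi},
$$\frac wZ=\frac{\tilde f(y)}{q(y)}\prod_{l=0}^{L-1}\frac{\pi^{l+1}(z_l)}{\pi^l(z_l)} .$$
Using the reversibility of $K_1,\ldots,K_{L-1}$ in turn, we obtain $\sP=(w/Z)\,\sQ$. Put $v=\bar w/Z\le2d^6$. We claim that
\begin{align}\label{eq:Pv}
\sQ(v^2)\le\sP(v)\le1+C\min(D,1).
\end{align}
The first inequality holds because $v\le w/Z$. For the second, note that under $\sP$, outside an event of probability $3d^{-10}$, we have $y\in\Omega$ and $\tilde f(y)/q(y)\le1+d^{-10}$. For such $y$,
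$$\int\frac{(\pi^{l+1})^2}{\pi^l}=\exp\Big(\Lambda\big(\tfrac{l+2}L\big)-2\Lambda\big(\tfrac{l+1}L\big)+\Lambda\big(\tfrac lL\big)\Big)\le e^{25D/L^2}.$$
By Lemma \ref{lem:mix} and the Cauchy--Schwarz inequality, $\int\pi^{l+1}(\diff z)\|K_l(z,\cdot)-\pi^l\|_\TV\le C\sqrt\delta$. Given $y$, the safe trajectory is thus within $CL\sqrt\delta\le Cd^{-9}$ of independent variables $z_l\sim\pi^{l+1}$. For these variables, the product above has mean at most $e^{25D/L}$. Hence $\sP(v)\le(1+d^{-10})e^{25D/L}+Cd^{-3}$, which proves \eqref{eq:Pv} since $D\ge1/d$.

Where $\varrho>0$ we have $v\ge d^6/2$, so $\sP(\varrho)\le Cd^{-6}$ by \eqref{eq:Pv}. Put $\alpha=\sQ(v)=1-\sP(\varrho)$. The ratio $\hat Z/Z$ has numerator $\sQ_N(v)$ and denominator $1-\sP_{N'}(\varrho)$, both of mean $\alpha$. Their variances are at most $C\min(D,1)/N$ and $C/(d^2n)$. Chebyshev's inequality gives the first bound in \eqref{eq:goal}.

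\paragraph{Proof of Theorem \ref{th:oracle}(ii)}
Here $D\to0$ and $N/n\to1$. Put $\bar g=\sQ(vg)/\alpha$ and $\hat g=\sQ_N(vg)/\sQ_N(v)$. Since $\int gf=\alpha\bar g+\sP(\varrho g)$,
$$\hat I(g)-\int gf=\sQ_N\big(v(g-\bar g)\big)+\big(\alpha-\sQ_N(v)\big)(\hat g-\bar g)+(\sP_{N'}-\sP)\big(\varrho(g-\hat g)\big).$$
The last term has second moment at most $C/(d^2n)$. The first two add up to $\alpha(\hat g-\bar g)$, so $\alpha|\hat g-\bar g|\le|\sQ_N(v(g-\bar g))|+2|\alpha-\sQ_N(v)|$. Both terms on the right have $L^4$ norm at most $Cd^6/\sqrt N$. The middle term therefore has $L^2$ norm at most $Cd^{12}/N=o(n^{-1/2})$.

The first term is an average of independent centered variables, bounded by $4d^6=o(\sqrt N)$. By \eqref{eq:Pv}, $\sQ((v-1)^2)\le CD$, so their variance is
$$\sQ\big(v^2(g-\bar g)^2\big)=\sP\big((1-\varrho)(g-\bar g)^2\big)+O(\sqrt D)=V(f,g)+O(\sqrt D).$$
All these bounds are uniform in $f_U$ and $g$. They give the first assertion, and Lindeberg's theorem gives the second. \qed

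\subsection{Integrals}\label{sec:stein}

\paragraph{Proof of Lemma \ref{lem:identity}}
Let $(P_t)$ be the Langevin semigroup of $\tilde f^\circ$. Since $-\nabla^2\log\tilde f^\circ\succeq I/2$ and $|G^\circ|\le1$, the reverse local Poincar\'e inequality \citep[Theorem 4.7.2]{bgl} gives $\|\nabla P_tG^\circ\|^2\le1/(2(e^t-1))$. So $u=\int_0^\infty\nabla P_tG^\circ\,\diff t$ satisfies $\|u\|\le3$. For smooth compactly supported $\varphi$, integrating the derivative of $t\mapsto\tilde f^\circ(\varphi P_tG^\circ)$ gives $\tilde f^\circ(u\cdot\nabla\varphi)=\tilde f^\circ(\bar G\varphi)$. A cutoff extends this to $\varphi=(1-B)\tilde f/\tilde f^\circ$, because $B$, $\nabla B$, $S$ and $S^\circ$ grow polynomially. We get
$$\tilde f\big(\bar G(1-B)\big)=\tilde f\Big(u\cdot\big((1-B)(S-S^\circ)-\nabla B\big)\Big).$$
Together with $\int gf=\tilde f(G)$, this is \eqref{eq:identity}. \qed

\medskip
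Fix $y$, write $\psi=\psi_y$ and $\pi\propto e^\psi\gamma$, and put $a=\pi(\nabla\psi)$, $a_0=\gamma(\nabla\psi)$ and $b=a-a_0$. By \eqref{eq:score} and \eqref{eq:psi}, $\sqrt Ta=S-S^\circ$ and $\sqrt Ta_0=-\nabla H(m^\circ)-S^\circ$. Hence
\begin{align}\label{eq:split}
S-S^\circ-\nabla B=\sqrt T\,b+\sqrt T(I-\nabla m^\circ)a_0-\nabla m^\circ\big(S^\circ+\nabla H^\circ(m^\circ)\big).
\end{align}
So the only unknown quantities in \eqref{eq:identity} at the point $y$ are $G(y)$, $H(m^\circ(y))$, $a$, $a_0$ and $b$.

We first estimate them in an \textit{ideal model}. In this model, independent draws from $\pi$ cost $\Gamma$ evaluations each, a directional derivative of $\psi$ costs two, and a Hessian-vector product costs $4d$. Note that $\Gamma\le Csd\log^4d$, because $sd\ge1$.

\begin{lemma}\label{lem:local}
Let $\Delta=D\log^4(d)/d^4$. In the ideal model, $Cd^4$ evaluations that do not depend on $g$ give independent unbiased estimates $\hat G,\hat H,\hat a,\hat a_0,\hat b$ of these five quantities. If $y\in\Omega$, then
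$$\Var(\hat G)+\Var(\hat H)\le C\Delta,\qquad\Cov(\hat a)+\Cov(\hat a_0)\preceq C\Delta I,\qquad\Cov(\hat b)\preceq Cs\Delta I .$$
\end{lemma}

\begin{proof}
Each estimate is an average of as many independent copies of some variable as $d^4$ evaluations allow. So we bound the product of the variance and the cost of one copy. Let $z\sim\pi$ and $\xi\sim\gamma$ be independent, and regard $g$ as a function of $z$.

Exchanging $z$ and $\xi$ multiplies their joint density by $e^{\psi(\xi)-\psi(z)}$. Consequently
$$G(y)=\gamma(g)+\E\Big[\big(g(z)-g(\xi)\big)\tanh\frac{\psi(z)-\psi(\xi)}2\Big],$$
where $\gamma(g)$ requires no evaluation. The mean $\Lambda'(1)-\Lambda'(0)$ and the variance $\Lambda''(1)+\Lambda''(0)$ of $\psi(z)-\psi(\xi)$ are at most $CD$. So the variable in brackets has second moment at most $C\min(D,1)$. It costs $\Gamma+2$ evaluations, and the product is at most $CD\log^4d$.

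For $\hat H$, use the two-point average from the proof of Lemma \ref{lem:learn}, which has variance at most $D$. For $\hat a$ and $\hat a_0$, use $\nabla\psi(z)$ and $\nabla\psi(\xi)$. By the Poincar\'e inequality their covariances are at most $\frac43s^2I$, and they cost at most $Cd\log^4d$.

For $\hat b$ we need to gain a further factor $s$. Let $(O_t)$ be the Ornstein--Uhlenbeck semigroup. For a Lipschitz $C^1$ function $F$, integration by parts gives $\frac{\diff}{\diff t}\pi(O_tF)=-e^{-t}\pi(\nabla\psi\cdot O_t\nabla F)$. Take $F=\partial_i\psi$ and integrate over $t\ge0$. With $\vartheta$ uniform on $[0,1]$ and independent of $(z,\xi)$, we find
$$b=\E[E],\qquad E=\nabla^2\psi(z')\nabla\psi(z),\qquad z'=\vartheta z+\sqrt{1-\vartheta^2}\,\xi .$$
Since $\|E\|\le s\|\nabla\psi(z)\|$, Lemma \ref{lem:var} and concentration give $\E\|E\|^4\le C(s^4d)^2$. Thus $\Sigma=\E[EE^\top]$ has trace at most $Cs^4d$, and only a few of its eigenvalues can be large.

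Form the empirical version $\hat\Sigma$ of $\Sigma$ from $d^2$ preliminary copies of $E$, so that $\E\|\hat\Sigma-\Sigma\|\le Cs^4$. Let $\Pi$ be the projection on the $\lceil sd\rceil$ leading eigenvectors of $\hat\Sigma$. By Weyl's inequality,
$$\E\|(I-\Pi)\Sigma(I-\Pi)\|_\op\le\frac{\operatorname{tr}\Sigma}{sd}+2\,\E\|\hat\Sigma-\Sigma\|\le Cs^3 .$$
Estimate $(I-\Pi)b$ with fresh copies of $(I-\Pi)E$. Each has covariance at most $Cs^3I$, on average over $\Pi$, and costs at most $Cd\log^4d$. Estimate $\Pi b$ with fresh copies of $\Pi(\nabla\psi(z)-\nabla\psi(\xi))$. Each has covariance at most $Cs^2I$ and needs only $2\lceil sd\rceil$ directional derivatives, so it costs at most $Csd\log^4d$. In both cases the product is at most $CsD\log^4d$. The sum $\hat b$ of the two estimates is unbiased given $\Pi$, and the bound on its covariance follows.
\end{proof}

\paragraph{End of the proof of Theorem \ref{th:main}}
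Draw $y\sim\tilde f$, by adding Gaussian noise to an exact draw from $f$. Let $\Xi$ be the expression in the large parentheses of \eqref{eq:identity}, rewritten with \eqref{eq:split} and $S-S^\circ=\sqrt Ta$, with the five estimates substituted. The only product of unknowns is $B\,u\cdot a$, and $\hat H$ and $\hat a$ are independent. So $\E\Xi=\int gf-\tilde f^\circ(G^\circ)$.

For $y\in\Omega$, the conditional mean of $\Xi$ is at most $CT\delta$ in absolute value. Recall that $\|u\|\le3$, $|\bar G|\le2$ and $\|I-\nabla m^\circ\|_\op\le s$. In the ideal model, the conditional variance of $\Xi$ is therefore at most
$$C\Delta(1+Ts+Ts^2)+C(\delta^2+\Delta)(T^2\delta^2+T\Delta)\le C\Delta,$$
because $Ts=\kappa$ and $T\Delta\le1$. Hence $\E[\Xi^2\mathbf 1_{y\in\Omega}]\le C\Delta$.

We now leave the ideal model. Replace each batch of draws from $\pi$ by a separate chain, started from an exact draw and run with the local kernel. Every draw still has law $\pi$ and the batches are still independent, so $\E\Xi$ is unchanged. For $y\in\Omega$, Lemma \ref{lem:mix} and \eqref{eq:good} couple the chains with independent draws, outside an event of probability $Cd^4\delta$. The event that $y\notin\Omega$ or that this coupling fails thus has probability at most $Cd^{-16}$.

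To bound its contribution, note that $\|m^\circ(y)\|+\|S^\circ(y)\|\le C(\sqrt d+\|y\|)$ by \eqref{eq:score}. In the variable $x$, every point that enters the averages has norm $O(\sqrt d)$ in each fixed $L^p$. So the estimate of $B$ is $O(d)$ in $L^8$, and the estimates of $S-S^\circ$ and $S-S^\circ-\nabla B$ are $O(\sqrt d)$ in $L^8$. Hence $\E\Xi^4\le Cd^6$. By the Cauchy--Schwarz inequality, the exceptional event adds at most $Cd^{-5}\le C\Delta$ to $\E\Xi^2$.

Next, replace $E$ by $\big(\nabla\psi(z'+t\nabla\psi(z))-\nabla\psi(z')\big)/t$. This vector is also bounded by $s\|\nabla\psi(z)\|$, so the variance bounds are unchanged. Given $z$ and $\vartheta$, a translation by a vector $e$ changes the law of $z'$ by at most $\|e\|/\sqrt{1-\vartheta^2}$ in total variation. The bias is therefore at most $Cst\,\pi(\|\nabla\psi\|^2)$. Finally, replace directional derivatives by difference quotients, whose error is at most $s$ times their step. Choosing $t$, and then this step, small enough in terms of $n$, $d$ and $\kappa$ changes $\E\Xi$ by at most $1/n$ and keeps $\E\Xi^2\le C\Delta$.

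One copy of $\Xi$ now costs at most $Cd^4$ evaluations, none of which depends on $g$. Let $\hat I(g)$ be $\tilde f^\circ(G^\circ)$ plus the average of $\lfloor cn/d^4\rfloor$ independent copies, clipped to $[-1,1]$. Its mean squared error is at most
$$C\Delta d^4/n+Cn^{-2}\le CD\log^4(d)/n .$$
This is the second bound in \eqref{eq:goal}. \qed

\begin{thebibliography}{}

\bibitem[Andrieu et~al.(2024)]{alpw}
Andrieu, C., A.~Lee, S.~Power, and A.~Q. Wang (2024). Explicit convergence bounds for Metropolis Markov chains: isoperimetry, spectral gaps and profiles. {\em Ann. Appl. Probab.} 34. arXiv:2211.08959.

\bibitem[Assaraf and Caffarel(1999)]{ac}
Assaraf, R. and M.~Caffarel (1999). Zero-variance principle for Monte Carlo algorithms. {\em Phys. Rev. Lett.} 83.

\bibitem[Bakry et~al.(2014)]{bgl}
Bakry, D., I.~Gentil, and M.~Ledoux (2014). {\em Analysis and Geometry of Markov Diffusion Operators}. Springer.

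\bibitem[Baliga(2026)]{baliga}
Baliga, K. (2026). Learning a distribution can be exponentially easier than learning its score. arXiv:2612.27425.

\bibitem[Beskos et~al.(2014)]{bcjw}
Beskos, A., D.~Crisan, A.~Jasra, and N.~Whiteley (2014). Error bounds and normalising constants for sequential Monte Carlo samplers in high dimensions. {\em Adv. in Appl. Probab.} 46.

\bibitem[Bizeul and Klartag(2025)]{bk}
Bizeul, P. and B.~Klartag (2025). Entropy and learning of Lipschitz functions under log-concave measures. arXiv:2509.10355.

\bibitem[Chatterjee and Diaconis(2018)]{cd}
Chatterjee, S. and P.~Diaconis (2018). The sample size required in importance sampling. {\em Ann. Appl. Probab.} 28.

\bibitem[Crisanti and Sommers(1992)]{cs}
Crisanti, A. and H.-J. Sommers (1992). The spherical $p$-spin interaction spin glass model: the statics. {\em Z. Phys. B} 87.

\bibitem[Delyon and Portier(2021)]{dp}
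Delyon, B. and F.~Portier (2021). Safe adaptive importance sampling: a mixture approach. {\em Ann. Statist.} 49. arXiv:1903.08507.

\bibitem[Eldan(2013)]{eldan}
Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. {\em Geom. Funct. Anal.} 23.

\bibitem[Ge et~al.(2020)]{gll}
Ge, R., H.~Lee, and J.~Lu (2020). Estimating normalizing constants for log-concave distributions: algorithms and lower bounds. In {\em STOC}. arXiv:1911.03043.

\bibitem[Hesterberg(1995)]{hes}
Hesterberg, T. (1995). Weighted average importance sampling and defensive mixture distributions. {\em Technometrics} 37.

\bibitem[Holzm\"uller and Bach(2025)]{hb}
Holzm\"uller, D. and F.~Bach (2025). Convergence rates for non-log-concave sampling and log-partition estimation. {\em J. Mach. Learn. Res.} 26.

\bibitem[Lee et~al.(2021)]{lst}
Lee, Y.~T., R.~Shen, and K.~Tian (2021). Structured logconcave sampling with a restricted Gaussian oracle. In {\em COLT}.

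\bibitem[Math\'e and Novak(2007)]{mn}
Math\'e, P. and E.~Novak (2007). Simple Monte Carlo and the Metropolis algorithm. {\em J. Complexity} 23.

\bibitem[Meng and Wong(1996)]{mw}
Meng, X.-L. and W.~H. Wong (1996). Simulating ratios of normalizing constants via a simple identity: a theoretical exploration. {\em Statist. Sinica} 6.

\bibitem[Meyer et~al.(2021)]{hutch}
Meyer, R.~A., C.~Musco, C.~Musco, and D.~P. Woodruff (2021). Hutch++: optimal stochastic trace estimation. In {\em SOSA}.

\bibitem[Neal(2001)]{neal}
Neal, R.~M. (2001). Annealed importance sampling. {\em Stat. Comput.} 11.

\bibitem[Oates et~al.(2017)]{ogc}
Oates, C.~J., M.~Girolami, and N.~Chopin (2017). Control functionals for Monte Carlo integration. {\em J. R. Stat. Soc. Ser. B} 79.

\bibitem[OpenAI(2026)]{openai}
OpenAI (2026). Subpolynomial query complexity for well-conditioned log-concave sampling. Preprint, github.com/openai/math.

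\bibitem[Roberts et~al.(1997)]{rgg}
Roberts, G.~O., A.~Gelman, and W.~R. Gilks (1997). Weak convergence and optimal scaling of random walk Metropolis algorithms. {\em Ann. Appl. Probab.} 7.

\bibitem[Ross and Bagnell(2010)]{rb}
Ross, S. and J.~A. Bagnell (2010). Efficient reductions for imitation learning. In {\em AISTATS}.

\bibitem[Titsias and Papaspiliopoulos(2018)]{tp}
Titsias, M.~K. and O.~Papaspiliopoulos (2018). Auxiliary gradient-based sampling algorithms. {\em J. R. Stat. Soc. Ser. B} 80.

\bibitem[Vyb\'iral(2020)]{vyb}
Vyb\'iral, J. (2020). A variant of Schur's product theorem and its applications. {\em Adv. Math.} 368. arXiv:1909.11726.

\end{thebibliography}

\end{document}
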